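\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Zh}{\mathcal Z}
\newcommand{\Oh}{\mathcal O}
\newcommand{\Kh}{\mathcal K}
\newcommand{\Ch}{\mathcal C}
\newcommand{\Dh}{\mathcal D}
\newcommand{\Eh}{\mathcal E}
\newcommand{\Jh}{\mathcal J}
\newcommand{\Nh}{\mathcal N}
\newcommand{\Fr}{\mathfrak F}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\id}{\mathrm{id}}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\Cs}{$\mathrm{C}^{*}$}
\newcounter{para}[section]
\renewcommand{\thepara}{\arabic{section}.\arabic{para}}
\newcommand{\bn}{\par\medskip\noindent\refstepcounter{para}\thepara\ }
\newenvironment{stmt}[1]{{\sc #1:} \it}{\par\smallskip}
\newenvironment{pf}{\noindent{\sc Proof:}}{\hfill\rule[-.2ex]{.25em}{1.8ex}\par}

\begin{document}

\title{{\sc $\Zh$-stability and rigidity of non-simple \Cs-algebras}}
\author{Claude}
\date{Autonomous unpublished manuscript}
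\setcounter{section}{-1}

\begin{abstract}
We show that a $*$-homomorphism between separable, nuclear, stable, $\Zh$-stable \Cs-algebras is approximately unitarily equivalent to an isomorphism if it is bijective on lower semicontinuous traces and a $\KK$-equivalence on every ideal. There is no restriction on the ideal lattice, and the UCT is not needed. As a consequence, we characterize AF algebras, and A$\T$ algebras of real rank zero, abstractly among $\Zh$-stable \Cs-algebras. This gives the torsion free case of Elliott's classification in real rank zero for $\Zh$-stable algebras whose ideals satisfy the UCT, without simplicity and without an inductive limit structure.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Elliott's program seeks to classify nuclear \Cs-algebras by $\mathrm K$-theory and traces. Regularity properties entered the subject because they single out the algebras for which this can be done. In \cite{Win}, Winter proved that separable, simple, nonelementary, unital \Cs-algebras of finite decomposition rank absorb the Jiang--Su algebra $\Zh$, and deduced new classification results from this. He also remarked that the theory works best for simple algebras, and that a non-simple version would be delicate.

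The simple case is now well understood. Separable, simple, unital, nuclear, $\Zh$-stable algebras which satisfy the Universal Coefficient Theorem (UCT) are classified by their Elliott invariants \cite{GLN,EGLN,TWW,CGSTW}. The Toms--Winter conjecture, in its nuclear dimension form, has recently been settled \cite{OA1,EHSSTW,Thi}. Regularity has also been pushed beyond the simple case: for separable nuclear algebras without elementary subquotients, $\Zh$-stability is equivalent to finite nuclear dimension \cite{RT,OA2}. It is natural to ask what regularity is good for in this generality.

For purely infinite algebras the answer is due to Kirchberg. Separable, nuclear, stable, $\Oh_\infty$-stable algebras are classified by ideal related $\KK$-theory \cite{Kir,Gab}. On the stably finite side there are classification theorems for non-simple inductive limits, such as AF algebras, A$\T$ algebras of real rank zero \cite{Ell}, and limits of interval algebras \cite{Rob12}. These theorems compare two algebras which are both known to have the required form, and do not say how to recognize that form. Even for AF algebras, an abstract characterization was asked for by Effros \cite{Eff}; the simple classification theorem supplies one only in the simple case.

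Our main result is a recognition principle for arbitrary ideal lattices. Write $T(A)$ for the cone of all lower semicontinuous traces $A_+\to[0,\infty]$.

\bn\label{main-intro}
\begin{stmt}{Theorem}
Let $A$ and $B$ be separable, nuclear, stable and $\Zh$-stable \Cs-algebras, and let $\iota:A\to B$ be a $*$-homomorphism. Suppose that
\begin{enumerate}
\item[(i)] the induced map $T(B)\to T(A)$ is bijective, and
\item[(ii)] for every ideal $J$ of $B$, the map $\iota^{-1}(J)\to J$ is a $\KK$-equivalence.
\end{enumerate}
Then $\iota$ is approximately unitarily equivalent to an isomorphism.
\end{stmt}

Two cases were known. For $\Oh_\infty$-stable algebras the theorem follows from \cite{Kir,Gab,DM,GabL}, and we use this case in the proof. The version for simple unital algebras is Schafhauser's $\KK$-rigidity theorem \cite{SchKK}, which is the closest earlier result and the model for our statement. In Theorem~\ref{main-intro} the algebras may have infinitely many ideals, unbounded traces, no projections, and finite as well as infinite subquotients.

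We comment on the hypotheses. Conditions (i) and (ii) hold for isomorphisms. The cone $T(A)$ contains the traces with values in $\{0,\infty\}$, so (i) also says that the ideal lattices agree. If all ideals satisfy the UCT, then (ii) just asks for isomorphisms on the $\mathrm K$-groups of ideals. Without $\Zh$-stability one obtains the conclusion for $\iota\otimes\id_\Zh$, and nothing more can be expected, as $A\to A\otimes\Zh$ always satisfies (i) and (ii).

It is easy to construct maps out of inductive limits. The theorem can therefore be used to identify an abstractly given algebra with a model.

\bn\label{AT-intro}
\begin{stmt}{Corollary}
Let $A$ be separable, nuclear and $\Zh$-stable, with real rank zero and stable rank one, and suppose that all ideals of $A$ satisfy the UCT. Then $A$ is an A$\T$ algebra if and only if the graded ordered group $\mathrm K_*(A)$ is unperforated. It is AF if and only if $\mathrm K_0(A)$ is unperforated and $\mathrm K_1(A)=0$.
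\end{stmt}

So the algebras of this kind with unperforated $\mathrm K_*$ are classified by ordered $\mathrm K$-theory. Here $\Zh$-stability may be replaced by finite decomposition rank together with the absence of elementary subquotients. We also show, without the UCT, that homotopy equivalent separable, unital, nuclear, $\Zh$-stable algebras of real rank zero are isomorphic. We do not claim a classification of all non-simple $\Zh$-stable algebras by invariants. By Theorem~\ref{main-intro}, what remains of that problem is to construct a single map in one direction.

The proof divides the problem into a von Neumann algebraic part and a $\KK$-theoretic part, as in \cite{SchAF,SchKK,CGSTW}. Those papers make the division along the trace-kernel ideal. For a non-simple algebra this ideal is too coarse: an element which is small for the traces on a quotient can be infinitely large for those on an ideal. We work in the bidual instead, which sees all traces at once. Mazur's lemma turns weak approximations into approximations whose error is small on average over $\Zh$. A free unitary then shows that the error has infinitely many orthogonal copies in a relative commutant. This provides enough room to correct the error by means of Kirchberg's theorem for $A\otimes\Oh_\infty$ and $B\otimes\Oh_\infty$.

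Several ingredients are borrowed. The use of freeness to pass from tracial to norm estimates goes back to Haagerup and Thorbj{\o}rnsen \cite{HT}, and it is available inside $\Zh$ by work of Ozawa and Robert \cite{Oza,Rob25}. Moving a small defect into a corner of a matrix cone is the mechanism of \cite{Win}, and of Matui and Sato's property (SI) \cite{MS}. We also use Robert's factorization into nilpotents \cite{Rob16} and Pimsner's Fock space picture of $\Oh_\infty$ \cite{Pim}. The results of \cite{OA1,OA2,EHSSTW,Thi} are not used.

Section~\ref{prelim} fixes notation and describes the ultrapowers we work in. Section~\ref{pictures} extracts what we need from purely infinite and from von Neumann algebras. Section~\ref{negligible} solves an extension problem and a uniqueness problem up to negligible errors, and Section~\ref{exact} removes these errors. The main result and its consequences are in Section~\ref{main}.

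\section{Preliminaries}\label{prelim}

\noindent
In this section we introduce weak equivalences, prove a norm estimate in a free product, and record a saturation property of ultrapowers.

\bn\label{notation}
{\sc Notation:} Ideals are closed and two-sided, and tensor products are minimal. We write $A^+$ for the forced unitization, $\Kh$ for the compact operators, and $D_\omega$ for the norm ultrapower along a fixed free ultrafilter. The Cuntz class of a positive element $x$ is $[x]$.

We refer to \cite{ERS} for $T(A)$. Tensoring with $\Kh$, or with a simple, unital, nuclear, monotracial algebra, does not change $T(A)$. For an ideal $I$, let $\tau_I$ be the trace which is $0$ on $I_+$ and $\infty$ elsewhere. Extension by $\infty$ identifies $T(I)$ with $\{\tau\in T(A)\mid\tau+\tau_I=\tau\}$. Every $\tau\in T(I)$ also has a \emph{smallest} extension to $A$, namely $a\mapsto\sup_\lambda\tau(a^{1/2}e_\lambda a^{1/2})$ for an approximate unit $(e_\lambda)$ of $I$. Normal traces on von Neumann algebras are allowed to be infinite, and need not be semifinite.

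Let $\tau_\Zh$ be the tracial state of $\Zh$. There is a unital copy of $C([0,1])$ in $\Zh$ on which $\tau_\Zh$ is Lebesgue measure. There are c.p.c.\ order zero maps $\varrho_n:M_n\to\Zh$ with $\tau_\Zh(\varrho_n(1))\to1$; see \cite{Ror04}.

\bn\label{weak}
\begin{stmt}{Definition}
A $*$-homomorphism $\iota:A\to B$ between separable \Cs-algebras is a weak equivalence if it satisfies {\rm(i)} and {\rm(ii)} of \ref{main-intro}.
\end{stmt}

The traces $\tau_J$ are exactly the idempotents of $T(B)$, and $\tau_J+\tau_{J'}=\tau_{J\cap J'}$. So for a weak equivalence, $J\mapsto I=\iota^{-1}(J)$ is an isomorphism of ideal lattices. It follows that $\iota$ is injective, that $\iota(I)$ generates $J$ as an ideal, and that $T(J)\to T(I)$ is bijective. The maps $\iota\otimes\id_\Kh$ and $\iota\otimes\id_\Zh$ are again weak equivalences.

\bn\label{free}
Let $\Fr$ be the reduced free product of $(\Zh,\tau_\Zh)$ and $C(\T)$ with Haar measure, and let $g\in C(\T)\subset\Fr$ be the canonical unitary. The algebra $\Fr$ is exact \cite{Dyk}, and it embeds unitally into $\Zh_\omega$ (\cite{Oza}; see also \cite{Rob25}).

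For a unital \Cs-algebra $D$ let $\E=\id\otimes\tau_\Zh:D\otimes\Zh\to D$, and use the same letter for the induced map on ultrapowers. Call $y\in(D\otimes\Zh)_\omega$ \emph{thin} if $\E(y^*y+yy^*)=0$. The thin elements form a closed subspace.

\smallskip\noindent
\begin{stmt}{Lemma}
If $y,z\in(D\otimes\Zh)_\omega$ are thin, then $yg^kz=0$ in $(D\otimes\Fr)_\omega$ for all $k\neq0$.
\end{stmt}

\begin{pf}
Let $Q$ be the projection of $L^2(\Fr)$ onto the span of $1$ and the reduced words whose first letter lies in $C(\T)$. Then $QxQ=\tau_\Zh(x)Q$ for $x\in\Zh$, and $(1-Q)g^k(1-Q)=0$ for $k\ne0$. Thus $g^k=Qg^k+(1-Q)g^kQ$. For $y,z\in D\otimes\Zh$ we get
\[
\|yg^kz\|\le\|yQ\|\,\|z\|+\|y\|\,\|Qz\|
=\|\E(y^*y)\|^{1/2}\|z\|+\|y\|\,\|\E(zz^*)\|^{1/2}.
\]
Apply this to representing sequences.
\end{pf}

\bn\label{large}
\begin{stmt}{Definition}
A unital \Cs-algebra $\Eh$ is large if, for all separable unital subalgebras $D\subset\Eh$ and $D\subset D'\subset(D\otimes\Fr)_\omega$, there is a $*$-homomorphism $D'\to\Eh$ extending the inclusion of $D$.
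\end{stmt}

\noindent
\begin{stmt}{Proposition}
If $D_0$ is separable, unital and nuclear, then $(D_0\otimes\Zh)_\omega$ is large.
\end{stmt}

\begin{pf}
Put $G=D_0\otimes\Zh$. By a system we mean finitely many conditions $\|p_i(x_1,\dots,x_r)\|<c_i$, including bounds on the $\|x_j\|$, where the $p_i$ are $*$-polynomials with coefficients in a given algebra.

Suppose a system over $G$ is solvable in $G\otimes\Fr$. As $G$ is nuclear, there is a $*$-homomorphism $G\otimes\Fr\to(G\otimes\Zh)_\omega$ fixing $G$, so the system is solvable in $G\otimes\Zh$. There are unital $*$-homomorphisms $G\otimes\Zh\to G$ which converge to the identity on $G\otimes1$, so it is solvable in $G$.

Since $\Fr$ is exact, there is a canonical $*$-homomorphism $G_\omega\otimes\Fr\to(G\otimes\Fr)_\omega$. Arguing in each coordinate, we see that a system over $G_\omega$ which is solvable in $G_\omega\otimes\Fr$ is solvable in $G_\omega$. The same then holds for a system over $D\subset G_\omega$ which is solvable in $(D\otimes\Fr)_\omega$.

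The required map $D'\to G_\omega$ is described by countably many norm conditions on the images of a countable dense set. Any finitely many of them can be met approximately. Countable saturation of $G_\omega$ (Kirchberg's $\varepsilon$-test) finishes the proof.
\end{pf}

\bn\label{units}
{\sc Remark:} We use largeness as follows. We construct countably many elements of $(D\otimes\Fr)_\omega$ which satisfy certain equations over $D$, and then replace them by their images in $\Eh$. Cuntz subequivalence and fullness in a relative commutant are preserved, since they have countably many witnesses.

For example, let $\Jh$ be an ideal in a separable subalgebra $\Ch\subset\Eh$. A quasicentral approximate unit yields a positive contraction $e\in\Eh\cap\Ch'$ with $ey=y$ for all $y\in\Jh$. We call $e$ a \emph{central unit} for $\Jh$. Given $z\in\Eh$ with $z\Jh=0$, we can arrange $ze=0$. Given a unitary $g\in\Eh$ with $\Jh g^k\Jh=0$ for all $k\ne0$, we can arrange $eg^ke=0$ for all $k\neq0$.

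\section{Purely infinite algebras and von Neumann algebras}\label{pictures}

\noindent
\emph{Throughout Sections \ref{pictures}--\ref{exact}, $A\subset B$ are separable, nuclear, stable, $\Zh$-stable \Cs-algebras, and the inclusion $\iota$ is a weak equivalence.} In this section we find approximate inverses of $\iota$, first after tensoring with $\Oh_\infty$ and then in the bidual.

\bn\label{kirchberg}
\begin{stmt}{Proposition}
There are $*$-homomorphisms $\alpha_n:B\to A\otimes\Oh_\infty$ and norm continuous paths $(U_{n,t})_{t\in[0,1]}$ of unitaries in $1+B\otimes\Oh_\infty$, from $U_{n,0}=1$ to $U_n:=U_{n,1}$, such that for all $a\in A$ and $b\in B$
\begin{gather*}
\|\alpha_n(a)-a\otimes1\|\to0,\qquad \|U_n(b\otimes1)U_n^*-\alpha_n(b)\|\to0,\\
\sup_t\|[U_{n,t},a\otimes1]\|\to0.
\end{gather*}
Moreover, each $\alpha_n|_A$ is approximately unitarily equivalent to $a\mapsto a\otimes1$.
\end{stmt}

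\begin{pf}
Regard $A\otimes\Oh_\infty$ and $B\otimes\Oh_\infty$ as tight algebras over $X=\mathrm{Prim}(B)$, using \ref{weak}. We need three results.
\begin{itemize}
\item An element of ideal related $E$-theory over $X$ is invertible if it is invertible on the ideal belonging to each open set \cite{DM}.
\item For separable nuclear algebras with continuous (for example, tight) actions of $X$, ideal related $E$-theory agrees with $\KK(X;\cdot,\cdot)$ \cite{GabL}.
\item For separable, nuclear, stable, $\Oh_\infty$-stable, tight algebras over $X$, every invertible $\KK(X)$-class is induced by an isomorphism. Two $*$-homomorphisms which induce the given identification of ideal lattices and have the same $\KK(X)$-class are asymptotically unitarily equivalent \cite{Kir,Gab}.
\end{itemize}
They give an isomorphism $\kappa:A\otimes\Oh_\infty\to B\otimes\Oh_\infty$ and a norm continuous path $(u_s)_{s\ge0}$ of multiplier unitaries of $B\otimes\Oh_\infty$ with $u_sxu_s^*\to\kappa(x)$ for $x\in A\otimes\Oh_\infty$.

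Fix finite subsets of $A$ and $B$ and a tolerance. For large $s$ put $\alpha(b)=\kappa^{-1}(u_s(b\otimes1)u_s^*)$. Then $\alpha(a)$ is close to $a\otimes1$ on the given subset of $A$, and $\alpha|_A$ is approximately unitarily equivalent to $a\mapsto a\otimes1$. The unitaries $u_r^*u_s$, $r\ge s$, almost commute with these $a\otimes1$, uniformly in $r$. As $r\to\infty$,
\[
u_r^*u_s(b\otimes1)u_s^*u_r=u_r^*\kappa(\alpha(b))u_r\longrightarrow\alpha(b).
\]
Stopping at a large $r$ gives a path as required, except that it consists of multipliers.

Write this path as a finite product of paths $\exp(ih_j(t))$, where each $h_j$ is norm continuous and self-adjoint with $h_j(0)=0$. Replace $h_j(t)$ by $e_\lambda h_j(t)e_\lambda$ for an approximate unit $(e_\lambda)$ of $B\otimes\Oh_\infty$. The new paths lie in $1+B\otimes\Oh_\infty$ and converge strictly to the old one, uniformly in $t$. So the estimates persist.
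\end{pf}

\bn\label{fock}
{\sc Notation:} Let $\pi_0$ be the Fock representation of $\Oh_\infty=\mathrm C^*(s_1,s_2,\dots)$ on the full Fock space $H$, and let $P$ be the vacuum projection. Put $\pi_1(s_j)=\pi_0(s_j)(1-P)$. Then $\pi_1$ is a representation with $\pi_1(1)=1-P$, and $\pi_0-\pi_1$ takes values in $\Kh=\Kh(H)$; cf.\ \cite{Pim}. We also write $\pi_i$ for $\id\otimes\pi_i$. Define
\[
V_{n,t}=\big(1+\pi_0(U_{n,t}-1)\big)\big(1+\pi_1(U_{n,t}-1)\big)^*\in1+B\otimes\Kh,\qquad V_n=V_{n,1}.
\]
By \ref{kirchberg}, conjugation by $1+\pi_0(U_n-1)$ moves $b\otimes1$ close to $\pi_0\alpha_n(b)$. Conjugation by $1+\pi_1(U_n-1)$ moves it close to $b\otimes P+\pi_1\alpha_n(b)$. Hence, for $b\in B$ and $a\in A$,
\begin{gather}
\big\|V_n\big(b\otimes P+\pi_1\alpha_n(b)\big)V_n^*-\pi_0\alpha_n(b)\big\|\to0,\label{V1}\\
\sup_t\|[V_{n,t},a\otimes1]\|\to0.\label{V2}
\end{gather}

\bn\label{vNU}
We shall use the following theorem of Ciuperca, Giordano, Ng and Niu \cite{CGNN}. Let $\varphi,\psi$ be unital $*$-homomorphisms from a separable, unital, nuclear \Cs-algebra to a countably decomposable von Neumann algebra $M$. Suppose that the range projections of $\varphi(c)$ and $\psi(c)$ are equivalent in $M$ for every $c$. Then $\psi$ is a point-weak$^*$ limit of unitary conjugates of $\varphi$.

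\smallskip\noindent
\begin{stmt}{Proposition}
Let $C$ be separable, stable and nuclear, and let $D$ be separable and unital. Let $\varphi,\psi:C\to D^{**}$ be $*$-homomorphisms with $\tau\varphi=\tau\psi$ for every normal trace $\tau$ on $D^{**}$. Then there is a bounded net of self-adjoint elements $x_\lambda\in D$ such that $e^{ix_\lambda}\varphi(c)e^{-ix_\lambda}\to\psi(c)$ $\sigma$-strong$^*$ly for all $c\in C$.
\end{stmt}

\begin{pf}
The algebra $D^{**}$ is a product of von Neumann algebras $M$ with separable preduals. We check the hypothesis above for the unital extensions to $C^+$, in each $M$.

In $M$, two projections are equivalent if all normal traces agree on them. This deals with $c\in C$. Now consider $\zeta+c$ with $0\neq\zeta\in\mathbb C$. By stability there is a multiplier projection $q\sim1$ of $C$ with $\|cq\|<|\zeta|$. Extend $\varphi$ normally to $C^{**}$. Then $\zeta+\varphi(c)$ is bounded below on $\varphi(q)+1-\varphi(1)$, and this projection is equivalent to $1$. So the range projection of $\zeta+\varphi(c)$ is equivalent to $1$, and likewise for $\psi$.

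Thus $\psi$ is a point-weak$^*$ limit of conjugates of $\varphi$ in $D^{**}$. Since all these maps are $*$-homomorphisms, the convergence is $\sigma$-strong$^*$. Finally, write each unitary as $e^{ix}$ with $\|x\|\le\pi$ and apply Kaplansky's density theorem.
\end{pf}

\bn\label{vNE}
\begin{stmt}{Proposition}
There is a $*$-homomorphism $\varphi:B\to A^{**}$ such that $\tau(\varphi(a))=\tau(a)$ for all $a\in A_+$ and all normal traces $\tau$ on $A^{**}$.
\end{stmt}

\begin{pf}
By exhaustion, it suffices to consider a nonzero central summand $M$ of $A^{**}$ with separable predual, and to construct $\varphi$ with values in some nonzero central summand of $M$. We suppress the map $A\to M$. Since $A$ is stable, $M$ is properly infinite.

Suppose first that every normal trace on $M$ takes only the values $0$ and $\infty$ on $A_+$. Isometries in $M$ with orthogonal ranges summing to $1$ give an isomorphism $\nu:M\bar\otimes\mathcal B(H)\to M$ with $\tau\nu=\tau\otimes\mathrm{Tr}$ for all normal traces $\tau$. Put $\varphi=\nu\pi_0\alpha_1$. By the last statement of \ref{kirchberg}, $\tau(\varphi(a))=(\tau\otimes\mathrm{Tr})(a\otimes1)=\tau(a)$.

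Otherwise there are a normal trace $\tau$ and $a_0\in A_+$ with $0<\tau(a_0)<\infty$. Let $I\subset A$ be the ideal generated by $a_0$. After passing to a central summand, $\tau$ is faithful and semifinite and $I$ is weakly dense in $M$. Thus $M=\pi_\tau(I)''$.

Let $J\subset B$ be the ideal corresponding to $I$, and let $\sigma\in T(J)$ be the unique extension of $\tau|_I$; see \ref{weak}. It is densely finite, because $I$ generates $J$. Put $N=\pi_\sigma(J)''$, with its faithful normal semifinite trace $\sigma$, and let $\pi:B\to N$ be the canonical extension of $\pi_\sigma$.

The decompositions $\sigma=\sigma_1+\sigma_2$ in $T(J)$ correspond, through $\sigma_1=\sigma(z\,\cdot)$, to the central elements $0\le z\le1$ of $N$. The same holds for $\tau$, $I$ and $M$. Since $T(J)\to T(I)$ is an affine bijection, we get a unital order isomorphism, hence a $*$-isomorphism, $\gamma$ from the centre of $N$ onto that of $M$, with
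\begin{equation}\label{centre}
\sigma(z\pi(a))=\tau(\gamma(z)a)\qquad(z\ge0\text{ central},\ a\in I_+).
\end{equation}

We claim that \eqref{centre} holds for all $a\in A_+$. The trace $\tau(\gamma(z)\,\cdot)$ on $A$ is the smallest extension of its restriction to $I$, which gives `$\ge$'. Let $\sigma_z\in T(B)$ extend it. By \eqref{centre} and injectivity of $T(J)\to T(I)$, the traces $\sigma_z$ and $\sigma(z\pi(\cdot))$ agree on $J$. The latter is the smallest extension from $J$, so $\sigma(z\pi(\cdot))\le\sigma_z$. This gives `$\le$'.

Both $M$ and $N$ are injective, properly infinite, and have separable predual. They are of type II, because $I$ and $J$ are $\Zh$-stable and a densely finite trace on $I\otimes\Zh$ is a product trace. By Connes's theorem \cite{Con} and disintegration, each is the tensor product of its centre with the hyperfinite II$_\infty$ factor. This factor has a trace scaling flow, so $\gamma$ extends to an isomorphism $\beta:N\to M$ with $\tau\beta=\sigma$.

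Put $\varphi=\beta\pi$. By the claim, $\tau(z'\varphi(a))=\tau(z'a)$ for all $a\in A_+$ and all central $z'\in M_+$. Every normal trace on $M$ is an increasing limit of traces $\tau(z'\,\cdot)$, so we are done.
\end{pf}

\section{Negligible errors}\label{negligible}

\noindent
We now bring the results on biduals down to a large algebra. The price is an error which is confined to the support of an element that is small in the following sense.

\bn\label{negl}
\begin{stmt}{Definition}
Let $C$ be a unital \Cs-algebra. A positive contraction $e\in C$ is negligible if $(\frac12-e)_+$ is full in $C$, and there is $m\in\mathbb N$ such that $k[e]\le m[1]$ in the Cuntz semigroup of $C$ for all $k\in\mathbb N$. A positive contraction $f\in C$ is sparse if there is a unitary $g\in C$ with $fg^kf=0$ for all $k\ne0$.
\end{stmt}

If $f$ is sparse, then the elements $g^kfg^{-k}$ are pairwise orthogonal, so $k[f]\le[1]$ for all $k$. Moreover, $f$ is not invertible in any nonzero quotient of $C$. Hence $(\delta-f)_+$ is full for every $\delta>0$.

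\bn\label{average}
\begin{stmt}{Lemma}
Let $\Eh$ be large and let $D\subset\Eh$ be a separable unital subalgebra. Let $\Lambda$ be a set with a filter, and let $\Nh\subset\ell^\infty(\Lambda,D)$ be a separable \Cs-subalgebra containing the constants. Let $\Nh_0$ consist of the elements of $\Nh$ which converge to $0$ $\sigma$-strong$^*$ly in $D^{**}$. Then there are
\begin{itemize}
\item a separable algebra $D\subset\Dh\subset\Eh$ and an ideal $\Dh_0\subset\Dh$,
\item a $*$-homomorphism $\mu:\Nh\to\Dh/\Dh_0$ which is the quotient map on $D$, and
\item a sparse element $f$ of $\Eh\cap D'$,
\end{itemize}
such that $fy=y$ for every $y\in\Dh$ whose class lies in $\mu(\Nh_0)$.
\end{stmt}

\begin{pf}
Let $(x_i)$ be dense in $\Nh_0$, and fix $n$. The tuple $(x_i^*x_i+x_ix_i^*)_{i\le n}$ converges weakly to $0$ in $D^n$. By Mazur's lemma there are $\lambda_1,\dots,\lambda_m\in\Lambda$ and convex coefficients $t_1,\dots,t_m$ such that
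\[
\Big\|\sum_jt_j\,(x_i^*x_i+x_ix_i^*)(\lambda_j)\Big\|<\frac1n\qquad(i\le n).
\]
Choose pairwise orthogonal positive contractions $h_j\in\Zh$ with $\tau_\Zh(h_j)\le t_j$ whose sum $h^{(n)}$ has trace greater than $1-1/n$. Put $\mu_n(x)=\sum_jx(\lambda_j)\otimes h_j$.

These data define a positive contraction $h\in\Zh_\omega$ of trace $1$ and a c.p.c.\ map $\tilde\mu:\Nh\to(D\otimes\Zh)_\omega$. The range of $\tilde\mu$ commutes with $h$, and
\[
\tilde\mu(x)\tilde\mu(y)=h\tilde\mu(xy),\qquad\tilde\mu(d)=hd\qquad(x,y\in\Nh,\ d\in D).
\]
Let $\Dh=\mathrm C^*(D,h,\tilde\mu(\Nh))$ and $\Dh_0=\overline{(1-h)\Dh}$. Then $\tilde\mu$ induces a $*$-homomorphism $\mu$ as required.

Let $\mathcal T=\tilde\mu(\Nh_0)+\Dh_0$ be the preimage of $\mu(\Nh_0)$ in $\Dh$. The elements of $\tilde\mu(\Nh_0)$ are thin, by the choice of the $t_j$. The elements of $\Dh_0$ are thin because $h$ is central and has trace $1$. By \ref{free}, $\mathcal Tg^k\mathcal T=0$ for $k\neq0$, where the unitary $g\in\Fr$ commutes with $D$.

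Move all of this into $\Eh$. Since $\Nh_0$ is closed under multiplication by constants, $\mathcal T$ is an ideal of $D+\mathcal T$. Take for $f$ a central unit for $\mathcal T$ with $fg^kf=0$ for $k\ne0$, as in \ref{units}.
\end{pf}

\bn\label{almostU}
\begin{stmt}{Proposition}
Let $\Eh$ be large, and let $\varphi,\psi:B\to\Eh$ be $*$-homomorphisms with the same restriction $\theta$ to $A$. Put $C=\Eh\cap\theta(A)'$. Then there are a unitary $R\in C$ and a negligible element $e$ of $C$, which commutes with $\psi(B)$, such that
\[
(1-e)\big(R\varphi(b)R^*-\psi(b)\big)=0\qquad(b\in B).
\]
\end{stmt}

\begin{pf}
Let $D=\mathrm C^*(1,\varphi(B),\psi(B))$. If $\tau$ is a normal trace on $D^{**}$, then $\tau\varphi$ and $\tau\psi$ are elements of $T(B)$ which agree on $A$, so they are equal. Let $(x_\lambda)$ be the net from \ref{vNU}, and apply \ref{average} to the algebra generated by $D$ and this net.

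Exponentiating a self-adjoint lift of $\mu((x_\lambda))$, we get a unitary $W\in\Dh$ such that the class of $W\varphi(b)W^*-\psi(b)$ lies in $\mu(\Nh_0)$ for each $b$. Therefore $v=(1-f)W$ satisfies
\[
v\varphi(b)=\psi(b)v,\qquad |v^*|=1-f.
\]
In particular, $v\in C$. It remains to replace $v$ by a unitary of $C$.

Let $C_0\subset C$ be a separable unital subalgebra which contains $v$ and $f$, and in which $f$ is sparse. Let $s_n\in M_n$ be the nilpotent shift, and put $h_n=\varrho_n(s_n)\varrho_n(s_n)^*\in\Zh$ with $\varrho_n$ as in \ref{notation}. Then $\tau_\Zh(h_n)\to1$. The element
\[
v\otimes h_n=\big(v\otimes\varrho_n(s_n)\big)\big(1\otimes\varrho_n(s_n)^*\big)
\]
is a product of two nilpotents. So it lies within $1/n$ of an invertible element $y_n\in C_0\otimes\Zh$. Write $y_n=|y_n^*|R_n$ with $R_n$ unitary.

In $(\mathrm C^*(D,C_0)\otimes\Fr)_\omega$ we obtain elements $h$ and $R$ with $vh=(1-f)hR$. The unitary $R$ commutes with $\theta(A)$, and $h$ commutes with $D$ and $C_0$. Put $e=1-(1-f)h$. Then $e$ commutes with $\psi(B)$, and
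\[
(1-e)R\varphi(b)R^*=hv\varphi(b)R^*=\psi(b)hvR^*=\psi(b)(1-e).
\]

Since $1-h$ is thin, it is sparse in $\Fr_\omega$ by \ref{free}. From $e\le f+(1-h)$ we get $k[e]\le2[1]$ for all $k$. The element $(\frac14-f)_+$ is full in $C_0$, and $(h-\frac34)_+$ is full in $\Fr_\omega$. These two algebras commute, so the product of the two elements is full in the algebra they generate. This product lies in the ideal generated by $(\frac12-e)_+$, because $(\frac34)^2>\frac12$. All witnesses for these relations commute with $\theta(A)$. Moving everything into $\Eh$, we see that $e$ is negligible in $C$.
\end{pf}

\bn\label{almostE}
\begin{stmt}{Proposition}
Let $\Eh$ be a large algebra containing $A^+$ unitally. Then there are a unitary conjugate $\theta:A\to\Eh$ of the inclusion, a negligible element $e$ of $\Eh\cap\theta(A)'$, and a $*$-homomorphism $\Gamma:C_0([0,1),B)\to\Eh$, such that
\[
\Gamma(k\otimes a)=k(e)\theta(a),\qquad e\Gamma(F)=\Gamma(tF),\qquad\theta(a)\Gamma(F)=\Gamma(aF)
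\]
for $a\in A$, $k\in C_0([0,1))$ and $F\in C_0([0,1),B)$. Here $t$ is the coordinate function.
\end{stmt}

\begin{pf}
Let $D=A^+$, and take $\varphi:B\to A^{**}$ from \ref{vNE}. Applying \ref{vNU} in both directions, we get nets of unitaries $u_\lambda=e^{ix_\lambda}$ and $w_\nu=e^{ix'_\nu}$ in $D$ with
\[
u_\lambda au_\lambda^*\to\varphi(a),\qquad w_\nu\varphi(a)w_\nu^*\to a\qquad(a\in A),
\]
$\sigma$-strong$^*$ly. By Kaplansky's theorem, after enlarging the first index set we may also choose bounded nets $y_\lambda(b)\in D$ converging $\sigma$-strong$^*$ly to $\varphi(b)$, for $b$ in a countable dense subset of $B$.

Give the set of pairs $(\lambda,\nu)$ the filter of iterated limits, in which the limit over $\lambda$ is taken first. Let $\Nh$ be generated by $D$ and the nets $(x_\lambda)$, $(x'_\nu)$ and $(y_\lambda(b))$. Let $\Nh^c\subset\Nh$ be the unital subalgebra generated by the nets $(u_\lambda au_\lambda^*)$ and $(y_\lambda(b))$. Taking limits is a $*$-homomorphism $\Nh^c\to D^{**}$ whose range contains $\varphi(B)$. Call its kernel $\Nh^c_0$. By the order of the limits, $\Nh_0$ contains the nets
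\begin{equation}\label{nullnets}
(w_\nu y_\lambda w_\nu^*)\ \text{ for }y\in\Nh^c_0,\qquad(w_\nu u_\lambda au_\lambda^*w_\nu^*-a)\ \text{ for }a\in A.
\end{equation}

Apply \ref{average}. Lift $\mu((u_\lambda))$ and $\mu((w_\nu))$ to unitaries $u,w\in\Dh$, and put $\theta(a)=uau^*$ and $C=\Eh\cap\theta(A)'$. Let $\Ch_0$ and $\Jh_0$ be the preimages of $\mu(\Nh^c)$ and $\mu(\Nh^c_0)$ in $\Dh$. Then $\theta(A)\subset\Ch_0$, and $\varphi$ induces a $*$-homomorphism $\bar\varphi:B\to\Ch_0/\Jh_0$ which agrees with $\theta$ on $A$.

By \eqref{nullnets}, $1-f$ annihilates $w\Jh_0w^*$ and all elements $w\theta(a)w^*-a$. Hence $z=u(1-f)w$ satisfies
\[
z\in C,\qquad z\Jh_0=0,\qquad zz^*=(1-f')^2,
\]
where $f'=ufu^*$ is sparse in $C$. Choose a central unit $e\in\Eh\cap\Ch_0'$ for $\Jh_0$ with $ze=0$. Since $k(e)\Jh_0=0$ whenever $k(1)=0$, the formula
\[
\Gamma(k\otimes b)=k(e)x,\qquad x\in\Ch_0\text{ any lift of }\bar\varphi(b),
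\]
defines a $*$-homomorphism. It satisfies the three identities.

We check that $e$ is negligible in $C$. The element $z$ is full, since $f'$ cannot equal $1$ in a nonzero quotient. As $z(\frac12-e)_+=\frac12z$, the element $(\frac12-e)_+$ is full as well. Next, $e$ is orthogonal to $z^*z$, and $[1]\le[zz^*]+[f']$. So $[e]+[1]\le[1]+[f']$. Iterating this gives $k[e]\le[1]+k[f']\le2[1]$ for all $k$.
\end{pf}

\section{From negligible errors to exact solutions}\label{exact}

\noindent
By \eqref{V1}, $B$ can be approximately conjugated into $A$ after adding the infinite representation $\pi_1\alpha_n$. We only need this representation over the support of a negligible element, and Lemma~\ref{transport} shows that this part of it fits into the complement. Propositions \ref{U} and \ref{E} then follow by computation.

\bn\label{setting}
{\sc Notation:} In \ref{room} and \ref{transport} we fix the following data:
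\begin{itemize}
\item a large algebra $\Eh$, a separable unital subalgebra $\Ch\subset\Eh$, and a $*$-homomorphism $\theta:A\to\Ch$;
\item a central element $e\in\Ch$ which is negligible in $\Eh\cap\theta(A)'$, and the ideal $\Jh\subset\Ch$ generated by $(e-\frac12)_+$;
\item a c.p.c.\ map $\Phi:B\to\Ch$ which induces a $*$-homomorphism $B\to\Ch/\Jh$ that agrees with $\theta$ on $A$.
\end{itemize}
With $P$ and $\pi_1$ as in \ref{fock}, put
\[
\Xi_n(b)=\Phi(b)\otimes P+(\theta\otimes\pi_1)(\alpha_n(b))\in\Ch\otimes\mathcal B(H).
\]
Let $\Xi:B\to(\Ch\otimes\mathcal B(H))_\omega$ be the induced map. The algebra $\mathfrak J=(\Jh\otimes\Kh)_\omega$ is an ideal in this ultrapower.

\bn\label{room}
\begin{stmt}{Lemma}
There are contractions $S_1,S_2,\ldots\in\Eh\cap\theta(A)'$ such that, for all $k,l$, all $x\in\Ch$ and all $y\in\Jh$,
\[
S_k^*xS_l=\delta_{kl}\,S_1^*xS_1,\qquad S_1^*S_1y=y,\qquad yS_k=0.
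\]
\end{stmt}

\begin{pf}
Put $r=(\frac12-e)_+$. Choose $m\in\mathbb N$ and a separable unital subalgebra $C_0\subset\Eh\cap\theta(A)'$ containing $e$, in which $[1]\le m[r]$ and $k[e]\le m[1]$ for all $k$.

Fix $n$. Choose a c.p.c.\ order zero map $\varrho:M_n\to\Zh$ and a nonzero $q\in\Zh_+$ with $\varrho(e_{11})q=q$. Since $\Zh$ is simple and nonelementary, there are a nonzero $q_1\in\Zh_+$ with $m^2[q_1]\le[q]$, and $k\in\mathbb N$ with $[1]\le k[q_1]$. In $C_0\otimes\Zh$ we have
\[
[e\otimes1]\le k[e\otimes q_1]\le m[1\otimes q_1]\le m^2[r\otimes q_1]\le[r\otimes q].
\]
So there is $S\in C_0\otimes\Zh$ such that $S^*S=\min\{1,4(e-\frac14)_+\}\otimes1$ and $SS^*$ lies in the hereditary subalgebra generated by $r\otimes q$. Then $(1\otimes\varrho(e_{11}))S=S$, and $(e-\frac12)_+S=0$. The elements $(1\otimes\varrho(e_{k1}))S$, $k\le n$, satisfy the required relations in $\mathrm C^*(\Ch,C_0)\otimes\Zh$. Let $n\to\omega$ and use that $\Eh$ is large.
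\end{pf}

\bn\label{transport}
\begin{stmt}{Lemma}
There are a separable algebra $\Ch\subset D\subset\Eh$ and a $*$-homomorphism $\Theta:\mathfrak J\to D_\omega$ such that, for $y\in\Jh$, $b\in B$ and $z\in\mathfrak J$,
\[
\Theta(y\otimes P)=y,\qquad\Theta(\Xi(b)z)=\Phi(b)\Theta(z),\qquad\Theta(z\Xi(b))=\Theta(z)\Phi(b).
\]
\end{stmt}

\begin{pf}
Let $D=\mathrm C^*(\Ch,S_1,S_2,\dots)$ with the $S_k$ from \ref{room}. Consider the closed right ideals
\[
Y=\overline{\Jh D},\qquad X=\overline{\mathrm{span}}\ \Ch S_1D
\]
as Hilbert $D$-modules. The algebra $\Ch$ acts on both by left multiplication. The ideal $\Jh$ acts on $Y$ by compact operators and annihilates $X$. So $\Phi$ defines a $*$-homomorphism $\rho:B\to\mathcal L(X)$, and $\rho|_A$ is multiplication by $\theta$.

Put $H'=(1-P)H$ and choose an orthonormal basis $(\xi_k)$ of $H'$. By \ref{room}, multiplication by $S_1$ is an isometric module map $Y\to X$ which intertwines $\theta$ and $\rho|_A$. Also by \ref{room},
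\[
L:X\otimes H'\to D,\qquad L(xS_1d\otimes\xi_k)=xS_kd\quad(x\in\Ch,\ d\in D),
\]
is an isometric module map. Its range is orthogonal to $Y$, and $L(\rho(b)\otimes1)=\Phi(b)L$.

Let $\hat U_n=1+(\rho\otimes\pi_1)(U_n-1)$, a unitary on $X\otimes H'$. Define an isometric module map $T_n:Y\otimes H\to D$ as follows. On $Y\otimes PH=Y$ it is the inclusion, and on $Y\otimes H'$ it is $L\hat U_n^*(S_1\otimes1)$.

The map $\Phi(b)T_n-T_n\Xi_n(b)$ vanishes on $Y\otimes PH$. Since $\alpha_n$ takes values in $A\otimes\Oh_\infty$, on $Y\otimes H'$ it equals
\[
L\Big((\rho(b)\otimes1)\hat U_n^*-\hat U_n^*(\rho\otimes\pi_1)(\alpha_n(b))\Big)(S_1\otimes1).
\]
By \ref{kirchberg}, therefore,
\begin{equation}\label{intertwine}
\|\Phi(b)T_n-T_n\Xi_n(b)\|\le\|U_n(b\otimes1)U_n^*-\alpha_n(b)\|\to0.
\end{equation}

Being isometric, $T_n$ induces a $*$-homomorphism
\[
\Theta_n:\Kh(Y\otimes H)\to D,\qquad|\eta\rangle\langle\eta'|\mapsto(T_n\eta)(T_n\eta')^*.
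\]
We compose it with the action of $\Jh\otimes\Kh$ on $Y\otimes H$. Then $\Theta_n(y\otimes P)=y$ for $y\in\Jh$.

For $z=\sum_i|\eta_i\rangle\langle\eta_i'|$, the vector $\zeta=\sum_i\eta_i(T_n\eta_i')^*$ has norm $\|z\|$, and
\[
\Phi(b)\Theta_n(z)-\Theta_n(\Xi_n(b)z)=\big(\Phi(b)T_n-T_n\Xi_n(b)\big)\zeta.
\]
By \eqref{intertwine}, the map $\Theta$ induced by the $\Theta_n$ satisfies the second identity. The third follows by taking adjoints.
\end{pf}

\bn\label{U}
\begin{stmt}{Proposition}
Let $\Eh$ be large. Any two $*$-homomorphisms $\varphi,\psi:B\to\Eh$ which agree on $A$ are unitarily equivalent.
\end{stmt}

\begin{pf}
Let $\theta$ be the common restriction. By \ref{almostU} we may assume that $(1-e)(\varphi(b)-\psi(b))=0$ for all $b$, where $e$ is negligible in $\Eh\cap\theta(A)'$ and commutes with $\psi(B)$. Taking adjoints, we see that $e$ commutes with $\varphi(B)$ too.

Apply \ref{transport} with $\Ch=\mathrm C^*(1,e,\varphi(B),\psi(B))$ and $\Phi=\psi$. The difference $\varphi-\psi$ takes values in $\Jh$. Put $\Xi'(b)=\Xi(b)+(\varphi(b)-\psi(b))\otimes P$. Then $\Theta(z\Xi'(b))=\Theta(z)\varphi(b)$ for $z\in\mathfrak J$.

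Let $V^\varphi$ and $V^\psi$ be the classes of the sequences of unitaries $1+(\varphi\otimes\id)(V_n-1)$ and $1+(\psi\otimes\id)(V_n-1)$. Apply $\varphi\otimes\id$ and $\psi\otimes\id$ to \eqref{V1}. Since both restrict to $\theta\otimes\id$ on $A\otimes\mathcal B(H)$, we obtain
\[
V^\varphi\,\Xi'(b)\,(V^\varphi)^*=\big((\theta\otimes\pi_0)(\alpha_n(b))\big)_n=V^\psi\,\Xi(b)\,(V^\psi)^*.
\]
Now $(V^\psi)^*V^\varphi=1+z$ with $z\in\mathfrak J$, and $(1+z)\Xi'(b)=\Xi(b)(1+z)$. In other words,
\[
(\varphi(b)-\psi(b))\otimes P+z\Xi'(b)-\Xi(b)z=0.
\]
Applying $\Theta$ gives $(1+\Theta(z))\varphi(b)=\psi(b)(1+\Theta(z))$. The element $1+\Theta(z)\in D_\omega$ is unitary, and we can move it into $\Eh$.
\end{pf}

\bn\label{E}
\begin{stmt}{Proposition}
Let $\Eh$ be a large algebra containing $A^+$ unitally. Then the inclusion of $A$ extends to a $*$-homomorphism $B\to\Eh$.
\end{stmt}

\begin{pf}
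Take $\theta$, $e$ and $\Gamma$ from \ref{almostE}. It suffices to extend $\theta$. Let $\Ch$ be generated by $1$, $e$, $\theta(A)$ and the range of $\Gamma$. Choose $k_0\in C_0([0,1))$ with $0\le k_0\le1$ and $k_0=1$ on $[0,\frac12]$, and put $\Phi(b)=\Gamma(k_0\otimes b)$. Modulo $\Jh$, the element $\Gamma(F)$ depends only on the restriction of $F$ to $[0,\frac12]$. So we are in the situation of \ref{setting}. Write $\bar\Phi:B\to\Ch/\Jh$ for the induced $*$-homomorphism.

Define $F_n\in C_0([0,1),B\otimes\Kh)$ by $F_n(t)=V_{n,\min\{1,2-2t\}}-1$. Then
\[
V_n'=1+(\Gamma\otimes\id)(F_n)
\]
is a unitary in $1+\Ch\otimes\Kh$ which lifts $1+(\bar\Phi\otimes\id)(V_n-1)$. By \eqref{V2}, we have $\|[V_n',\theta(a)\otimes1]\|\to0$ for $a\in A$. Consider the $*$-homomorphisms
\[
\Psi_n:B\to\Ch\otimes\mathcal B(H),\qquad\Psi_n(b)=(V_n')^*\,(\theta\otimes\pi_0)(\alpha_n(b))\,V_n',
\]
and the $*$-homomorphism $\Psi$ which they induce into the ultrapower. By \ref{kirchberg}, $\Psi(a)=\theta(a)\otimes1$ for $a\in A$.

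The difference $\Psi_n(b)-\Xi_n(b)$ lies in $\Ch\otimes\Kh$. Its image in $(\Ch/\Jh)\otimes\Kh$ is
\[
(\bar\Phi\otimes\id)\Big(V_n^*\pi_0\alpha_n(b)V_n-b\otimes P-\pi_1\alpha_n(b)\Big),
\]
which tends to $0$ by \eqref{V1}. Hence $\delta(b):=\Psi(b)-\Xi(b)$ lies in $\mathfrak J$. With $\Theta$ from \ref{transport}, put
\[
\varphi(b)=\Phi(b)+\Theta(\delta(b))\in D_\omega.
\]
This map is linear and $*$-preserving. Multiplicativity of $\Psi$ says that
\[
\big(\Phi(b)\Phi(b')-\Phi(bb')\big)\otimes P+\Xi(b)\delta(b')+\delta(b)\Xi(b')+\delta(b)\delta(b')-\delta(bb')=0.
\]
Applying $\Theta$, we get $\varphi(b)\varphi(b')=\varphi(bb')$.

For $a\in A$ we have $\Xi(a)=\Phi(a)\otimes P+\theta(a)\otimes(1-P)$. So $\delta(a)=(\theta(a)-\Phi(a))\otimes P$, and $\varphi(a)=\theta(a)$. Finally, use largeness to move $\varphi$ into $\Eh$.
\end{pf}

\section{The main result and its consequences}\label{main}

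\noindent
We now combine Propositions \ref{U} and \ref{E} with an intertwining argument. The rest of the section is devoted to applications.

\bn\label{A}
\begin{stmt}{Theorem}
Let $\iota:A\to B$ be a weak equivalence between separable, nuclear, $\Zh$-stable \Cs-algebras. Suppose that $A$ and $B$ are stable, or that $A$, $B$ and $\iota$ are unital.

Then $\iota$ is approximately unitarily equivalent to an isomorphism.
\end{stmt}

\begin{pf}
Consider the stable case, and regard $\iota$ as an inclusion. The algebras $(A^+\otimes\Zh)_\omega\subset(B^+\otimes\Zh)_\omega$ are large by \ref{large}. By \ref{E} there is a $*$-homomorphism $\varphi:B\to(A^+\otimes\Zh)_\omega$ with $\varphi(a)=a\otimes1$ for $a\in A$. Since $A$ is full in $B$, the range of $\varphi$ lies in the ideal $(A\otimes\Zh)_\omega$.

By \ref{U} there is a unitary $R\in(B^+\otimes\Zh)_\omega$ with $R^*(b\otimes1)R=\varphi(b)$ for all $b\in B$. In particular, $R$ commutes with $A\otimes1$. Lifting $R$, we find unitaries $R_n\in B^+\otimes\Zh$ such that, along $\omega$,
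\begin{equation}\label{criterion}
\|[R_n,a\otimes1]\|\to0,\qquad\mathrm{dist}\big(R_n^*(b\otimes1)R_n,\ A\otimes\Zh\big)\to0
\end{equation}
for all $a\in A$ and $b\in B$.

Now consider the inclusion $A\otimes\Zh^{\otimes\infty}\subset B\otimes\Zh^{\otimes\infty}$. Given finite subsets of $A\otimes\Zh^{\otimes m}$ and $B\otimes\Zh^{\otimes m}$, place the $\Zh$-leg of $R_n$ in the $(m+1)$-st factor. By \eqref{criterion} we obtain multiplier unitaries which almost commute with the first set and conjugate the second set almost into $A\otimes\Zh^{\otimes\infty}$. By the one-sided intertwining argument \cite[Propositions 2.3.5 and 7.2.1]{RorB}, the map $\iota\otimes\id_{\Zh^{\otimes\infty}}$ is approximately unitarily equivalent to an isomorphism.

We have $\Zh^{\otimes\infty}\cong\Zh$, and the first factor embeddings $A\to A\otimes\Zh$ and $B\to B\otimes\Zh$ are approximately unitarily equivalent to isomorphisms \cite{TW}. So the same is true of $\iota$.

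In the unital case, $\iota\otimes\id_\Kh$ is approximately unitarily equivalent to an isomorphism $\kappa$. After conjugating, we may assume that $\kappa(1\otimes e_{11})=1\otimes e_{11}$. The implementing unitaries then almost commute with $1\otimes e_{11}$, and we can cut everything down by this projection.
\end{pf}

\bn\label{RR0}
We recall some standard facts about an exact algebra $A$ of real rank zero. Its ideals are generated by projections, and $T(A)$ is the set of additive maps from the Murray--von Neumann semigroup $V(A)$ to $[0,\infty]$; cf.\ \cite{ERS}. So a map between two such algebras which is an isomorphism on $V$ satisfies \ref{main-intro}(i).

Our first application does not involve the UCT. For simple algebras it is due to Schafhauser \cite{SchKK}.

\smallskip\noindent
\begin{stmt}{Corollary}
Let $A$ and $B$ be separable, nuclear, $\Zh$-stable \Cs-algebras of real rank zero which are homotopy equivalent. Then $A\otimes\Kh\cong B\otimes\Kh$. If both are unital, then $A\cong B$.
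\end{stmt}

\begin{pf}
A homotopy equivalence $\iota$ induces an isomorphism on $V$, hence on traces and ideals. A homotopy of endomorphisms starting at the identity preserves the class of each projection, so it preserves every ideal. Thus $\iota$ restricts to a homotopy equivalence on each ideal, and is a weak equivalence. If $A$ and $B$ are unital, then so is $\iota$, because a projection homotopic to $1$ equals $1$. Now apply \ref{A}.
\end{pf}

\bn\label{model}
Recall that $\mathrm K_*(A)=\mathrm K_0(A)\oplus\mathrm K_1(A)$ is ordered by the classes $([p],[u])$, where $p\in A\otimes\Kh$ is a projection and $u$ is a unitary in the corner determined by $p$. A circle algebra is a finite direct sum of algebras $M_k(C(\T))$.

Suppose that $A$ is separable, with real rank zero and stable rank one. Elliott \cite{Ell} showed that $\mathrm K_*(A)$ then has the Riesz decomposition property. He also showed that, if it is unperforated, it is an inductive limit of the graded ordered groups of circle algebras. For an ideal $I$, the map $\mathrm K_*(I)\to\mathrm K_*(A)$ is injective, and its image is generated by the positive pairs $([p],[u])$ with $p\in I\otimes\Kh$.

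The next lemma follows the method of \cite{Ell}. We include a proof, since the target is not assumed to be an inductive limit.

\smallskip\noindent
\begin{stmt}{Lemma}
Let $A$ be separable, stable and $\Zh$-stable, with real rank zero and stable rank one, and suppose that $\mathrm K_*(A)$ is unperforated. Then there are an A$\T$ algebra $C$, of real rank zero and without elementary subquotients, and a $*$-homomorphism $C\to A$ which induces an isomorphism of graded ordered groups on $\mathrm K_*$.
\end{stmt}

\begin{pf}
Let $\Delta_N\in M_{N^2}$ be the diagonal unitary in which each $N$-th root of unity occurs $N$ times. We first show that for each $\varepsilon>0$ and all sufficiently large $N$ the following holds.
\begin{itemize}
\item[($*$)] If $u$ and $v$ are homotopic unitaries in a unital algebra of real rank zero, then $u\oplus\Delta_N$ is within $3\varepsilon$ of a unitary conjugate of $v\oplus\Delta_N$.
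\end{itemize}
By Lin's theorem \cite{Lin}, unitaries in the identity component are limits of unitaries with finite spectrum. So there are unitaries $u=u_0,u_1,\dots,u_l=v$ with consecutive distances less than $\varepsilon$, where $l$ depends only on $\varepsilon$. Put $w=\bigoplus_{i=1}^l(u_i\oplus u_i^*)$. Then $u\oplus w$ is within $\varepsilon$ of a permutation of $v\oplus w$. Again by \cite{Lin}, for large $N$ the unitary $w$ is within $\varepsilon$ of a unitary whose spectrum consists of $N$-th roots of unity. If $N\ge2l$, this unitary is equivalent to a direct summand of $\Delta_N$. This proves ($*$).

Write $\mathrm K_*(A)=\varinjlim\mathrm K_*(C_n)$ with circle algebras $C_n$. A connecting map is given by multiplicities $m_{ij}\ge0$ and degrees $d_{ij}$, where $d_{ij}=0$ if $m_{ij}=0$. By $\Zh$-stability \cite{Ror04} and real rank zero, for every $x\in\mathrm K_0(A)_+$ and every $k$ there is $y\in\mathrm K_0(A)_+$ with $ky\le x\le(k+1)y$. Such relations hold at some finite stage. So by telescoping we can make all nonzero multiplicities as large as we please.

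We now choose $*$-homomorphisms $\varphi_n:C_n\to C_{n+1}$ inductively, enlarging the matrix sizes as needed. Let $z_i$ be the canonical unitary in a rank one corner of the $i$-th summand of $C_n$. When $m_{ij}\ne0$, let $\varphi_n$ send $z_i$, in the $j$-th summand, to the matrix
\[
\mathrm{diag}(z^{d_{ij}},\Delta_{N_n},1,\dots,1)
\]
of size $m_{ij}$. Here $N_n$ is chosen large compared with a finite set $F_n\subset C_n$ and the tolerance $2^{-n}$, and we telescope so that $m_{ij}>N_n^2$. We arrange that $\varphi_n(F_n)\subset F_{n+1}$ and that the $F_n$ have dense union in $C=\varinjlim C_n$.

For large $N_n$, the ordered eigenvalue functions of $\varphi_n(x)$ are almost constant for each self-adjoint $x\in F_n$. So $C$ has real rank zero \cite{BBEK}. As all nonzero multiplicities exceed $1$, no quotient of $C$ has a minimal projection. Thus $C$ has no elementary subquotients.

Since $A$ is stable, there are $*$-homomorphisms $\psi_n:C_n\to A$ inducing the canonical maps on $\mathrm K_*$. By cancellation, after a unitary conjugation $\psi_{n+2}\varphi_{n+1}$ agrees with $\psi_{n+1}$ on the constant functions. The two images of each $z_j$ are then unitaries in a common corner with the same $\mathrm K_1$-class, so they are homotopic in that corner. Apply ($*$) to their $d_{ij}$-th powers, for each pair $(i,j)$. It follows that $\psi_{n+2}\varphi_{n+1}\varphi_n$ and $\psi_{n+1}\varphi_n$ are unitarily equivalent to within $2^{-n}$ on $F_n$. A one-sided approximate intertwining gives the required map $C\to A$.
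\end{pf}

\bn\label{AT}
\begin{stmt}{Corollary}
Let $A$ be separable, nuclear and $\Zh$-stable, with real rank zero and stable rank one, and suppose that all ideals of $A$ satisfy the UCT.
\begin{enumerate}
\item[(i)] $A$ is an A$\T$ algebra if and only if $\mathrm K_*(A)$ is unperforated.
\item[(ii)] $A$ is AF if and only if $\mathrm K_0(A)$ is unperforated and $\mathrm K_1(A)=0$.
\item[(iii)] The algebras in {\rm(i)} are classified up to isomorphism by $\mathrm K_*(A)$ together with the graded dimension range.
\end{enumerate}
\end{stmt}

\begin{pf}
The conditions in (i) and (ii) are clearly necessary. Suppose that $\mathrm K_*(A)$ is unperforated, and take $\iota:C\to A\otimes\Kh$ from \ref{model}. It is an isomorphism on $V$, and hence on traces by \ref{RR0}. By \ref{model} it is an isomorphism on the $\mathrm K$-theory of each ideal. All these ideals satisfy the UCT, so $\iota$ is a weak equivalence.

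Robert and Tikuisis \cite{RT} showed that separable algebras of real rank zero and finite decomposition rank without elementary subquotients are $\Zh$-stable. This applies to $C$. So $A\otimes\Kh\cong C\otimes\Kh$ by \ref{A}. Now $A$ has an approximate unit of projections. Corners of A$\T$ algebras are A$\T$, and so are inductive limits of A$\T$ algebras. This proves (i). Statements (ii) and (iii) follow from (i) and Elliott's classification of A$\T$ algebras of real rank zero \cite{Ell}.
\end{pf}

\smallskip
By the result of \cite{RT} just quoted, the corollary also applies if $A$ has finite decomposition rank and no elementary subquotients, in place of being $\Zh$-stable. The decomposition rank is then at most one in case (i), and zero in case (ii).

\bn
Real rank zero is not essential for arguments of this kind.

\smallskip\noindent
\begin{stmt}{Corollary}
Let $A$ be separable, unital, nuclear and $\Zh$-stable, with stable rank one and $\mathrm K_1(A)=0$, and suppose that all ideals of $A$ satisfy the UCT. Let $C$ be a unital inductive limit of interval algebras with $(\mathrm{Cu}(C),[1])\cong(\mathrm{Cu}(A),[1])$. Then $A\cong C\otimes\Zh$.
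\end{stmt}

\begin{pf}
By \cite{Rob12}, every unit preserving morphism from $\mathrm{Cu}(C)$ to the Cuntz semigroup of a unital algebra of stable rank one is induced by a unital $*$-homomorphism. So we get $\iota:C\to A$ inducing the given isomorphism. It is bijective on traces \cite{ERS}, and on the Cuntz semigroups of all quotients.

These quotients are unital of stable rank one. Their $\mathrm K_0$-groups are therefore determined by their Cuntz semigroups, and their $\mathrm K_1$-groups vanish. By the five lemma, $\iota$ is an isomorphism on the $\mathrm K$-theory of each ideal. Apply \ref{A} to $\iota\otimes\id_\Zh$.
\end{pf}

\bn
Finally, we obtain a criterion for tensorial absorption. For $\Oh_\infty$-stable algebras it was proved by Gabe \cite{GabL}.

\smallskip\noindent
\begin{stmt}{Corollary}
Let $A$ be separable, nuclear and $\Zh$-stable, and let $D$ be a strongly self-absorbing \Cs-algebra with a trace. Then $A\cong A\otimes D$ if and only if the first factor embedding $I\to I\otimes D$ is a $\KK$-equivalence for every ideal $I$ of $A$.

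In particular, if all ideals of $A$ satisfy the UCT, then $A$ absorbs $M_{p^\infty}$ if and only if multiplication by $p$ is invertible on $\mathrm K_*(I)$ for every ideal $I$.
\end{stmt}

\begin{pf}
The algebra $D$ is simple, nuclear and monotracial, and $D$-stability passes to ideals and is invariant under stable isomorphism \cite{TW}. If the condition holds, then $A\otimes\Kh\to A\otimes\Kh\otimes D$ is a weak equivalence, and \ref{A} applies. The converse is well known: for a $D$-stable algebra, the first factor embedding is asymptotically unitarily equivalent to an isomorphism \cite{DW}.
\end{pf}

\end{document}
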